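\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\vec n}
\newcommand{\pl}{\partial}
\newcommand{\g}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{Closed Asymptotic Curves and the Optimal Exponent of Thickness\\ in Korn's Inequality for Hyperbolic Shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
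\maketitle

\begin{quote}\small
{\bf Abstract}\quad We study the first Korn inequality for a clamped shell of thickness $h$ whose middle surface is an arbitrary Lipschitz region of negative curvature. We give a necessary and sufficient condition for the Korn constant to scale like $h^{4/3}$, and show that otherwise it is $O(h^{3/2})$. For every infinitesimally rigid analytic middle surface we determine the optimal exponent. It is a rational number, computed from the closed asymptotic curves. The exponents below $8/5$ that occur for such surfaces are exactly $(8m-4)/(5m-2)$, $m=1,2,\dots$
\end{quote}

\section{Introduction}

This paper has two aims: to decide which clamped hyperbolic shells satisfy the first Korn inequality with a constant of order $h^{4/3}$, and to find the optimal exponent of the thickness $h$ when they do not.

The known exponents depend only on the sign of the Gaussian curvature. They are $1$ for elliptic, $3/2$ for parabolic and $4/3$ for hyperbolic shells \cite{GH,Ha,Y2}. In the hyperbolic case Harutyunyan \cite{Ha} assumed a single principal coordinate system. Yao \cite{Y1} replaced this by the assumption that the middle surface is a non-characteristic region, and suggested that this assumption may not be needed to solve the strain equations. Chen and Yao have since obtained the exponent $4/3$ for some annular shells of mixed type \cite{CY1}. They also obtained it for the nonlinear inequality on a patch with a global asymptotic chart and a uniformly positive equilibrium stress \cite{CY2}.

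In these works the asymptotic curves carry information from the boundary to the whole hyperbolic region. A negatively curved surface may, however, contain closed asymptotic curves \cite{Ko}. Han and Khuri \cite{HK} treated them, under a nondegeneracy condition, in the rigidity problem for tight surfaces. At the other extreme, Ghomi, Qiu, Raffaelli and Zhang \cite{GQRZ} construct a ruled band of closed asymptotic curves with smooth, compactly supported infinitesimal isometries, which force the exponent $2$. We show that infinitely many exponents lie between these two cases.

Let $M\subset\R^3$ be a connected $C^\infty$ surface with unit normal $\n$, Levi-Civita connection $D$, second fundamental form $\Pi=\nabla\n$ and Gaussian curvature $\kappa<0$. Let $S$ be a relatively compact Lipschitz domain in $M$, of any topology. Set $\Omega=\{q+t\n(q): q\in S,\ |t|<h/2\}$ and
$$K(h)=\inf\Big\{\frac{\|\sym\nabla y\|^2_{L^2(\Omega)}}{\|\nabla y\|^2_{L^2(\Omega)}}:\ 0\ne y\in H^1(\Omega,\R^3),\ y=0\text{ on }\pl S\times(-h/2,h/2)\Big\}.$$
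All estimates are for small $h$, and $\asymp$ means two-sided bounds with constants independent of $h$. The strain tensor of a displacement $y=W+w\n$ of $S$ is $\Upsilon(y)=\sym DW+w\Pi$. We say that $S$ is {\it rigid} if $y\in H^1_0(S,\R^3)$ and $\Upsilon(y)=0$ imply $y=0$.

The asymptotic curves form two transverse foliations of $M$. A closed leaf $\g$ is called {\it trapping} if $S$ contains an open collar of $\g$ on at least one side. In particular every closed leaf in $S$ is trapping. Let $x$ be a parameter on an arc of the other foliation that crosses $\g$ at $x=0$, and let $P(x)$ be the return map along $\g$. If $P'(0)\neq1$, then $\g$ is {\it nondegenerate}, or of multiplicity $1$. Otherwise it is {\it degenerate}, and it has {\it multiplicity} $m\ge2$ if
$$P(x)=x+p_mx^m+O(x^{m+1}),\qquad p_m\ne0 .$$

\begin{thm}\label{t1}
If $S$ is rigid and all its trapping curves are nondegenerate, then $K(h)\asymp h^{4/3}$. In every other case
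$$ch^2\le K(h)\le Ch^{3/2}.$$
\end{thm}

In Section 3 we assign an {\it index} $k_\g\in\mathbb Q\cup\{\infty\}$ to each trapping curve of finite multiplicity, and to every trapping curve when $M$ is analytic. It is read off from the formal factorization of an ordinary differential operator. An explicit resonance in this factorization defines the {\it critical} curves. Put
$$\mu(k)=2-\frac2{k+3},\qquad\mu(\infty)=2.$$

\begin{thm}\label{t2}
Let $S$ be rigid. Suppose that $M$ is real analytic, or that all trapping curves have finite multiplicity. Then the indices have a maximum $k$, where $k=0$ if there is no trapping curve, and
\begin{equation}\label{exp}
\lim_{h\to0}\frac{\log K(h)}{\log h}=\mu(k).
\end{equation}
In particular the optimal exponent is rational. If $k<\infty$ and the curves of index $k$ lie in $S$ and are not critical, then $K(h)\asymp h^{\mu(k)}$.
\end{thm}

The small indices are determined by the return map and one integral. Let $\g$ be degenerate. Near $\g$ choose nonvanishing fields $X_1,X_2$ along the two foliations as follows. The field $X_1$ orients $\g$ in the direction of $P$, the bracket $[X_1,X_2]$ is tangent to $\g$ along $\g$, and $X_2x=1$ at the base point. Write $D_{X_j}X_l=\Ga_{jl}^1X_1+\Ga_{jl}^2X_2$ and set
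\begin{equation}\label{J}
J=\oint_\g\Ga_{11}^2\,\Ga_{22}^1\,dt ,
\end{equation}
where $t$ is the time of $X_1$. The conditions determine $X_2$ on $\g$, and the form in \eqref{J} is unchanged when $X_1$ is multiplied by a positive function.

\begin{thm}\label{t3}
Let $\g$ be a trapping curve whose index is defined.

$(i)$ If $\g$ is nondegenerate, then $k_\g=0$.

$(ii)$ If $\g$ has multiplicity $2$, then $k_\g=1$, and $\g$ is critical only if $J=-5p_2/4$.

$(iii)$ Let $\g$ have multiplicity $m\ge3$ and let $J\ne0$. Then $k_\g=2-2/m$ if $Jp_mx^m<0$ on a side where $S$ contains a collar of $\g$, and $k_\g=1$ otherwise. The curve is not critical.

$(iv)$ If $P$ is the identity and $J\ne0$, then $k_\g=1$ and $\g$ is not critical.

$(v)$ In all remaining cases $k_\g\ge2$.
\end{thm}

\begin{thm}\label{t4}
For every $m\ge1$ there is a rigid region $S$ of an analytic surface with
$$K(h)\asymp h^{(8m-4)/(5m-2)}.$$
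These numbers $4/3,\ 3/2,\ 20/13,\ 14/9,\dots$ are the only exponents below $8/5$ of rigid analytic hyperbolic shells. The exponents $2-2/(m+2)$, $m\ge2$, also occur for such shells.
\end{thm}

\begin{rem}
Suppose that a function $\phi$ near $\overline S$ has no critical points and nowhere asymptotic level curves, as does the parameter $s$ on the rectangles and annuli of types (I), (II) in \cite{Y1}. Then $\overline S$ contains no closed asymptotic curve. Also $S$ is rigid: multiply \eqref{Wj} by $e^{-\lambda\phi}W_j$ with $\lambda$ large and integrate. So these regions fall under the first case of Theorem \ref{t1}.
\end{rem}

\begin{rem}
Our lower bounds use a smooth surface and a fully clamped edge, while \cite{Y1} allows $C^3$ surfaces and partial boundary data on its special regions. Our upper bounds hold a fortiori under weaker boundary conditions. We do not determine the exact exponent in $[3/2,2]$ for non-rigid regions, or for non-analytic surfaces with a trapping curve of infinite multiplicity.
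\end{rem}

The proofs do not pass through the estimate $\|W\|_{L^2}\le C\|\Upsilon(y)\|_{L^2}$ of \cite{Ha,Y1}. We estimate the second derivatives of $W$. At that level a nondegenerate closed curve controls its neighbourhood as the boundary does. This is an elementary case of the radial estimates used for wave attractors; see \cite{CS,DZ}. At a degenerate curve we average the strain equations along the curve. The Fourier transform of the averaged equation has a singular point at infinity, in general irregular, which fixes the loss of derivatives.

\section{Two Model Equations on $\R$}

\subsection{A singular point at infinity}

By a {\it series} we mean a formal sum $\tau=\sum_{r\le r_0}c_r\xi^r$ with $c_r\in\mathbb C$ and $r\in q^{-1}\mathbb Z$ for some integer $q\ge1$. Its degree is its largest exponent, and $\deg_+=\max(\deg,0)$. Real and imaginary parts are taken termwise. We call $\tau$ {\it negative} if $\re\tau$ has positive degree and a negative leading coefficient. Let
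$$\vt=i\xi\frac d{d\xi},\qquad T_j=\vt-\tau_j,\qquad \cP=T_1\cdots T_m .$$
With $\tau$ ranging over real series, define
\begin{equation}\label{d}
d(\tau)=\sum_{j=1}^m\deg_+(\tau-\tau_j),\qquad d=\min_\tau d(\tau),\qquad d^+=\min_{\tau\text{ not negative}}d(\tau).
\end{equation}
For $m\ge1$ the minimum $d$ is attained at some $\re\tau_l$. Indeed, if $l$ minimizes $\deg(\tau-\re\tau_l)$, then $d(\re\tau_l)\le d(\tau)$. Let $\widetilde\cP$ be obtained from $\cP$ by replacing every negative $\tau_j$ by $i\xi^{\deg\tau_j}$. This does not change $d(\tau)$ if $\tau$ is not negative. Hence $d^+$ is the number $d$ of $\widetilde\cP$, and it is attained at $0$ or at some $\re\tau_l$.

For $\Delta=\tau_j-\tau_l=T_l-T_j$ and any series $c$ we have
\begin{equation}\label{swap}
T_jT_l-(T_l+c)(T_j-c)=\vt(\Delta+c)+c\Delta+c^2 .
\end{equation}
Let $\nu=\deg_+\Delta$. If $\nu>0$, iteration of $c\mapsto-(\vt\Delta+\vt c+c^2)/\Delta$ gives a series $c=-i\nu+(\text{terms of negative degree})$ for which \eqref{swap} vanishes. So two such factors can be interchanged exactly, without changing the function $d(\tau)$.

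For any $\nu\ge0$, we call the replacement of adjacent factors $T_jT_l$ by $(T_l-i\nu)(T_j+i\nu)$ a {\it transposition}. The result of several transpositions depends only on the resulting permutation. Let $\Sigma$ be the finite set of $s\in\R$ such that $\deg(s+\im\tau)<0$ for a factor $\vt-\tau$ of $\cP$ or of a product obtained from it by transpositions.

In the rest of this subsection the $\tau_j$ are finite sums. For $I\subset\{1,\dots,m\}$ let $T_I$ be the product of the $T_j$, $j\in I$, in increasing order. Put $|\zeta|_s^2=\int\xi^{2s}|\zeta|^2\,d\xi/\xi$.

\begin{lem}\label{l21}
For $s\notin\Sigma$ there are $\xi_0\ge1$ and $C$ such that
$$|\zeta|_{s+d}+\sum_I|T_I\zeta|_s\le C|\cP\zeta|_s\quad\text{for}\quad\zeta\in C_c^\infty(\xi_0,\infty).$$
\end{lem}

\begin{proof}
For $T=\vt-\tau$ we have
$$\im\int\xi^{2r}(T\zeta)\bar\zeta\,\frac{d\xi}\xi=-\int(r+\im\tau)\,\xi^{2r}|\zeta|^2\frac{d\xi}\xi .$$
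Taking $r=s'+\frac12\deg_+\im\tau$, we get, for $\xi_0$ large,
\begin{equation}\label{first}
|\zeta|_{s'+\deg_+\im\tau}\le C|T\zeta|_{s'}\quad\text{if}\quad\deg(s'+\im\tau)\ge0 .
\end{equation}

Call a convergent series {\it bounded} if its degree is $\le0$, and {\it small} if its degree is $<0$. If $b$ is bounded, then $[T_j,b]=\vt b$ is small. Also $[T_j,T_l]=\vt\Delta=b(T_l-T_j)$ with $b$ bounded. This gives the following fact.

$(*)$ Reordering the factors of $T_I$ and adding constants to them changes $T_I$ by a combination of the $T_{I'}$, $I'\subsetneq I$, with bounded coefficients.

By \eqref{swap}, a transposition changes $T_jT_l$ by $b(T_l-T_j)$ or by $b$, with $b$ small. Moving $T_j$ to the right end by transpositions therefore gives
$$\cP=\cP_jT_j'+\sum_Ib_IT_I,\qquad b_I\text{ small}.$$
Here $T_j'-T_j$ is constant and $\cP_j$ is the product of the other factors, shifted by constants. The set $\Sigma$ of $\cP_j$ is contained in that of $\cP$. Let $d_j$ be the number $d$ of $\cP_j$.

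We use induction on $m$, the case $m=0$ being trivial. Let $A=\sum_I|T_I\zeta|_s$. The induction hypothesis for $\cP_j$, applied to $T_j'\zeta$, bounds $|T_j'\zeta|_{s+d_j}$ and the norms of all subproducts of $\cP_j$ applied to $T'_j\zeta$ by $C|\cP\zeta|_s+o(1)A$ as $\xi_0\to\infty$. By \eqref{first}, $|\zeta|_s$ has the same bound. By $(*)$ and induction on $|I|$, so has every $|T_I\zeta|_s$. Hence
$$A+\sum_j|T_j'\zeta|_{s+d_j}\le C|\cP\zeta|_s .$$

Let $\nu=\max_{j,l}\deg_+(\re\tau_l-\tau_j)$. Since $d_j$ is attained at some $\re\tau_l$, we have $d\le d_j+\nu$. Thus $|T_j'\zeta|_{s+d-\nu}\le C|\cP\zeta|_s$ for all $j$. If $\nu=0$, then $d=0$ and we are done. If $0<\nu=\deg\im\tau_j$ for some $j$, we apply \eqref{first} to $T_j'$. Otherwise some $T_l'-T_j'$ is multiplication by a function of degree $\nu$. In each case $|\zeta|_{s+d}\le C|\cP\zeta|_s$.
\end{proof}

We write $\hat u(\xi)=\int e^{-ix\xi}u\,dx$.

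\begin{pro}\label{p21}
Let $\deg\tau_j<1$ for all $j$, and let $k\ge0$ and $\ve>0$. Let $u\in H^3(\R)$ be real and supported in $[-1,1]$, and suppose that $\cP\hat u=\hat F+\hat R$ for $\xi>1$. Then for large $\La$
\begin{equation}\label{ode}
\|u''\|_{L^2(\R)}\le C\La^\ve\big(\La^{2+k}\|F\|_{H^{-k-d}}+\La^{-1}\|u\|_{H^3}\big)+C\big(\|R\|_{H^3}+\|u\|_{L^2}\big).
\end{equation}
If $5/2\notin\Sigma$, one may take $\ve=0$. If the factors with negative $\tau_j$ stand to the left of the others, then \eqref{ode} with $\ve>0$ also holds with $\|u''\|_{L^2(0,1)}$ on the left and $d^+$ in place of $d$.
\end{pro}

\begin{proof}
{\bf Step 1.} We bound $\|\xi^2\hat u\|_{L^2(0,\infty)}$ by the right side $A$ of \eqref{ode}, without using that $u$ is real or compactly supported. For real $u$ this gives \eqref{ode}.

Decreasing $\ve$, we may assume $s=5/2+\ve\notin\Sigma$ and $s\le3$. In $L^2(d\xi/\xi)$ the adjoint of $\cP$ is $\cP^*=(\vt-\bar\tau_m)\cdots(\vt-\bar\tau_1)$. It has the same number $d$, and its exceptional set is $-\Sigma$. We apply Lemma \ref{l21} to $\cP^*$ with the weight $-s$. Let $\chi=\chi_0(\xi/\La)$ be smooth, equal to $1$ for $\xi\le\La$ and to $0$ for $\xi\ge2\La$. For $\zeta\in C_c^\infty(\xi_0,\infty)$,
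$$(\chi\hat u,\cP^*\zeta)=(\hat F+\hat R,\chi\zeta)-(\hat u,[\cP^*,\chi]\zeta).$$
The commutator is a combination of subproducts of $\cP^*$ whose coefficients are uniformly bounded and supported in $[\La,2\La]$. So, with all norms taken over $(\xi_0,\infty)$,
$$|(\chi\hat u,\cP^*\zeta)|\le C\big(|\chi(\hat F+\hat R)|_{s-d}+|1_{[\La,2\La]}\hat u|_s\big)|\cP^*\zeta|_{-s}\le CA|\cP^*\zeta|_{-s}.$$
By the Hahn--Banach theorem, $\chi\hat u=z_1+z_0$ on $(\xi_0,\infty)$ with $|z_1|_s\le CA$ and $\cP z_0=0$. Also $|z_0|_s<\infty$, since $\chi\hat u$ vanishes for large $\xi$. Such solutions $z_0$ form a fixed finite-dimensional space, on which $\|\cdot\|_{L^2(\xi_0,2\xi_0)}$ is a norm. Hence $|z_0|_s\le C(\|u\|_{L^2}+|z_1|_s)$, and $|\chi\hat u|_{5/2}\le CA$. The frequencies $\xi<\xi_0$ and $\xi>\La$ contribute at most $C\|u\|_{L^2}+C\La^{-1}\|u\|_{H^3}$.

{\bf Step 2.} Write $\cP=\cP_-\cP_+$ and $\widetilde\cP=\widetilde\cP_-\cP_+$, where $\cP_-$ collects the negative factors. Choose $0<\sigma<1$ smaller than every positive exponent in the $\tau_j$. In the variable $x$, the factor $T_j$ is the pseudodifferential operator with symbol $x\xi-i-\tau_j(\xi)$, where we extend $\tau_j$ smoothly from $\xi\ge1$, by zero for $\xi\le0$. We use the calculus of \cite[\S\S18.4--18.6]{Ho} for the metric $\langle\xi\rangle^{2-2\sigma}dx^2+\langle\xi\rangle^{-2}d\xi^2$. Both $T_j$ and the corresponding factor of $\widetilde\cP$ have the weight
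$$m_j=|x|\langle\xi\rangle+\langle\xi\rangle^{\max(\sigma,\deg\tau_j)}.$$
Let $\rho$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $\xi_1$ large let $\Psi$ have the left symbol
$$\psi=\rho(-x)\,\rho(x\xi^{1-\sigma})\,\rho(\xi-\xi_1).$$
On the support of $\psi$ we have $x\xi\ge-2\xi^\sigma$, so $|x\xi-\tau_j|\ge cm_j$ for every negative $\tau_j$. On the support of $\nabla\psi$, for large $\xi$, either $x\asymp1$ or $-x\xi\asymp\xi^\sigma$, so the same inequality holds for all $j$. The parametrix construction on these sets gives, modulo smoothing operators,
$$\widetilde\cP_-\Psi=A_1\cP_-,\qquad\widetilde\cP_-[\cP_+,\Psi]=A_2\cP,\qquad\text{hence}\qquad\widetilde\cP\Psi=(A_1+A_2)\cP .$$
The symbols of $A_1,A_2$ lie in $S^0_{1,1-\sigma}$ and vanish for $\xi\le1$. These operators are bounded on all Sobolev spaces. Thus Step 1 applies to $\widetilde\cP$ and $\Psi u$, with the number $d^+$. The part of $\Psi u$ with negative frequencies is a smoothing operator applied to $u$. Finally, on $(0,1)$ the functions $u$ and $2\re\Psi u$ differ by a compactly supported Fourier multiplier applied to $u$. This proves the last assertion.
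\end{proof}

\subsection{A degenerate transport equation}

Let $I=(-2\delta,2\delta)$ and $\pl^{-1}u=\int_0^xu$. Let $p,a_1,\dots,a_N$ be real and smooth on $\overline I$. Assume that either $p\equiv0$, or $p$ is $x^m$ times a nonvanishing smooth function, with $m\ge2$.

\begin{pro}\label{p22}
Let $\omega\in\R$, $|\omega|\ge1$, and let $u\in H^3(I)$ solve
$$i\omega u+pu'-p'u+\sum_{j=1}^Na_j\pl^{-j}u=F+R .$$
Then for large $\La$, uniformly in $\omega$,
$$\|u''\|_{L^2(-\delta,\delta)}\le C\big(\La^3\|F\|_{L^2}+\La^{-1}\|u\|_{H^3}+\|R\|_{H^3}+\|u\|_{H^1}\big).$$
\end{pro}

\begin{proof}
Denote the right side by $A$, and let $A_0=\|R\|_{H^3}+\|u\|_{H^1}$. Two differentiations give, for $U=u''$,
$$(pU)'+i\omega U=F''+Y,\qquad Y=bu'+Y_1,\qquad b=p''-a_1,\qquad\|Y_1\|_{H^1}\le CA_0 .$$
Put $e=\exp\big((i\omega)^{-1}\int_0^xb\big)$, so that $|e|=1$, and $V=e\,(U-Y/(i\omega))$. It suffices to estimate $V$. We have $\|V\|_{H^1}\le C(\|u\|_{H^3}+A_0)$. Since $(pY)'=pbU+p(b'u'+Y_1')+p'Y$,
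$$(pV)'+i\omega V=eF''+x^{m-1}G,\qquad\|G\|_{L^2}\le CA_0,$$
where the last term is absent if $p\equiv0$. Let $V_\La=\varphi_\La*V$ with an even mollifier of width $1/\La$. On $(-\delta,\delta)$,
$$\|V-V_\La\|_{L^2}+\La^{-1}\|V_\La'\|_{L^2}\le CA,\qquad\|\varphi_\La*(eF'')\|_{L^2}\le C\La^2\|F\|_{L^2}.$$
This settles the case $p\equiv0$.

Otherwise let $\eta=\La^{-1/m}$ and $\rho=|x|+\eta$, so that $\rho^{1-m}\le\La$. The operator $V\mapsto(pV_\La-\varphi_\La*(pV))'$ has a kernel of size $O(\La\rho^{m-1})$ supported in $|x-x'|\le1/\La$. It maps $1$ to $p'-\varphi_\La*p'=O(\La^{-2})$. Writing $V(x')=V(x)+(V(x')-V(x))$, we see that its value on $V$, multiplied by $\rho^{1-m}$, has $L^2$ norm at most $C\La^{-1}\|V\|_{H^1}$. Therefore
$$(pV_\La)'+i\omega V_\La=\Phi,\qquad\|\rho^{1-m}\Phi\|_{L^2(-\delta,\delta)}\le CA .$$
For $|x|\le2\eta$ we have $|p|\le C/\La$ and $|i\omega+p'|\ge1$. Hence $|V_\La|\le|\Phi|+C\La^{-1}|V_\La'|$ there, which gives the desired bound on this interval. For $x>0$ we have $\big||pV_\La|'\big|\le|\Phi|$, because $\omega$ is real. Integrating from a point of $[\eta,2\eta]$ and averaging over that point gives
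$$|V_\La(x)|\le\frac Cx\int_0^x\big(1_{[\eta,2\eta]}|V_\La|+\rho^{1-m}|\Phi|\big)\quad\text{for}\quad x\ge2\eta .$$
Hardy's inequality bounds the $L^2$ norm of this by $CA$. The side $x<0$ is treated in the same way.
\end{proof}

\section{Linear Strain Equations, Proof of Theorem \ref{t3}}

For a tangent field $W$ put
$$w_W=-\langle DW,\Pi\rangle/|\Pi|^2,\qquad LW=\Upsilon(W+w_W\n).$$
Thus $LW$ is the part of $\Upsilon(W+w\n)$ orthogonal to $\Pi$, for any $w$. Let $X_1,X_2$ span the two asymptotic directions, and let $W_j=\langle W,X_j\rangle$. As in \cite[Proposition 3.1]{Y1},
\begin{equation}\label{Wj}
X_jW_j=\Ga_{jj}^1W_1+\Ga_{jj}^2W_2+LW(X_j,X_j),\qquad j=1,2,
\end{equation}
and the two functions $LW(X_j,X_j)$ determine $LW$. The operator $\sym D$ has an injective symbol. By elliptic regularity, $S$ is rigid if and only if the only $W\in H^2(M)$ supported in $\overline S$ with $LW=0$ is $W=0$.

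Let $\g$ be a closed leaf, say of the first foliation. Parametrize it by $t\in\R/\mathbb Z$ and extend $t$ as a constant along the second foliation. We obtain coordinates $(t,x)$ near $\g=\{x=0\}$ in which we may take
\begin{equation}\label{coord}
X_1=\pl_t+p(t,x)\pl_x,\qquad X_2=\pl_x,\qquad p(t,0)=0 .
\end{equation}
Here $p$ may be replaced by any $\tilde p$ with $\tilde p(t,0)=0$ and the same return map. Indeed, if $\Phi_t,\tilde\Phi_t$ are the flows, then $(t,x)\mapsto(t,\tilde\Phi_t\Phi_t^{-1}x)$ is periodic in $t$ and does this. If $\g$ is degenerate, the coordinate $x/\Phi_t'(0)$ gives $p=O(x^2)$.

A smooth germ of a diffeomorphism of $(\R,0)$ with $0<P'(0)\ne1$ is smoothly linearizable \cite{St}. One with $P'(0)=1$ and finite multiplicity is the time-one map of a smooth vector field \cite{Ta}. So we may assume that
\begin{itemize}
\item $p=\lambda x$ if $\g$ is nondegenerate, with $\lambda>0$ after reversing $t$ if necessary;
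\item $p=p(x)=p_mx^m+O(x^{m+1})$ if $\g$ has multiplicity $m\ge2$;
\item $p\equiv0$ if $P$ is the identity. In this case the coordinates are analytic if $M$ is.
\end{itemize}
A trapping curve with collars in $S$ on both sides lies in $S$, since $S$ is Lipschitz. If it has only one, we take it to be on the side $x>0$.

\begin{pro}\label{p31}
In the coordinates \eqref{coord} there is a smooth function $\varrho>0$ such that $u=W_1/\varrho$ and $v=W_2/\varrho$ satisfy
\begin{equation}\label{sys}
(\pl_t+p\pl_x-p_x)u=\alpha v+f_1,\qquad\pl_xv=\beta u+f_2,
\end{equation}
where $\alpha=\Ga_{11}^2$, $\beta=\Ga_{22}^1$ and $f_j=LW(X_j,X_j)/\varrho$.
\end{pro}

\begin{proof}
Let $\omega=\Pi(X_1,X_2)$ and $G=\det(X_1,X_2,\n)$. The Codazzi equation and the parallelism of the area form give
$$X_1\log|\omega|=\Ga_{11}^1+\Ga_{12}^2-2\Ga_{21}^2,\qquad X_1\log|G|=\Ga_{11}^1+\Ga_{12}^2,$$
and the same formulas with $1$ and $2$ exchanged. From $[X_1,X_2]=-p_xX_2$ we get $\Ga_{12}^2-\Ga_{21}^2=-p_x$ and $\Ga_{12}^1=\Ga_{21}^1$. For $\varrho=|\omega G|^{1/2}$ this yields $\Ga_{11}^1=X_1\log\varrho+p_x$ and $\Ga_{22}^2=X_2\log\varrho$. Now use \eqref{Wj}.
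\end{proof}

We next eliminate $v$ and the dependence on $t$. We work with formal operators $\sum_{j\ge j_0}b_j(t,x)\pl^{-j}$, where $\pl=\pl_x$, the $b_j$ are smooth and real, and $\pl^{-1}b=\sum_{n\ge0}(-1)^n(\pl_x^nb)\pl^{-1-n}$.

\begin{lem}\label{l31}
Let $p=p(x)$ be as in Section 2.2. There are formal operators
$$B=1+\sum_{j\ge1}b_j(t,x)\pl^{-j},\qquad H=p\pl-p'+\sum_{j\ge1}a_j(x)\pl^{-j}$$
such that $a_1(0)=-J$ and
\begin{equation}\label{nf}
B\,(\pl_t+p\pl-p'-\alpha\pl^{-1}\beta)=(\pl_t+H)B .
\end{equation}
If $p\equiv0$ and $M$ is analytic, the $a_j$ are analytic.
\end{lem}

\begin{proof}
Conjugation by $1+b\pl^{-j}$ does not affect the terms of order above $-j$, and subtracts $(\pl_t+p\pl_x+jp')b$ from the coefficient of $\pl^{-j}$. We can thus replace these coefficients, one after another, by their means in $t$, provided we can solve
$$(\pl_t+p\pl_x+jp')b=r\quad\text{whenever}\quad\int_0^1r\,dt=0 .$$
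The first step gives $a_1=-\int_0^1\alpha\beta\,dt$. If $p\equiv0$ we integrate in $t$, which preserves analyticity.

Otherwise expand in powers of $x$. As $p=O(x^2)$, the equation expresses the $t$-derivative of each Taylor coefficient of $b$ as a Taylor coefficient of $r$ plus a constant linear combination of the earlier ones. So all of them can be found, periodic and with mean zero. By Borel's lemma we may now assume that $r$ is flat at $x=0$. On each side use the variable $y=\int dx/p$, for which $|y|\asymp|x|^{1-m}$ as $x\to0$. The equation becomes $(\pl_t+\pl_y)(|p|^jb)=|p|^jr$, and flatness means rapid decay of all derivatives as $|y|\to\infty$. Integration from infinity along the lines $t-y=\text{const}$ gives a flat solution on each side.
\end{proof}

\medskip\noindent{\bf The index.}\quad A nondegenerate curve has index $0$ and is not critical. Let $\g$ be a degenerate trapping curve, of finite multiplicity or on an analytic surface. In the latter case $P$ has finite multiplicity or is the identity, so Lemma \ref{l31} applies in both cases. If $H=0$, put $k_\g=\infty$.

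Otherwise the leading term of $H$ is $x^me(x)\pl^{-\ell}$ with $e(0)\ne0$. For a curve of finite multiplicity, $\ell=-1$ and $m$ is the multiplicity. If $P$ is the identity, $\ell\ge1$ and $m\ge0$. Near $x=0$ there is $E=\sum_{j\ge0}e_j(x)\pl^{-j}$, with $e_0=1/e$, such that
\begin{equation}\label{H0}
H_0=EH=x^m\pl^{-\ell}+\sum_{j>\ell}q_j(x)\pl^{-j},\qquad q_j\text{ real polynomials of degree}<m .
\end{equation}
Indeed the coefficient of $\pl^{-\ell-j}$ in $EH$ is $x^mee_j$ plus a known function, and we choose $e_j$ to cancel the Taylor remainder of that function. On the Fourier side $x=i\pl_\xi$ and $\pl=i\xi$, and
$$\cP=i^\ell\xi^{m+\ell}H_0$$
is a monic polynomial of degree $m$ in $\vt$ over $\mathbb C((\xi^{-1}))$. Every such operator factors as $\cP=(\vt-\tau_1)\cdots(\vt-\tau_m)$ with series $\tau_j$. This is the classical formal factorization theorem, see \cite[Chapter 3]{PS}. With \eqref{d} we define
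\begin{equation}\label{index}
k_\g=m+\ell-d\quad\text{if }\g\subset S,\qquad k_\g=m+\ell-d^+\quad\text{otherwise}.
\end{equation}
We call $\g$ {\it critical} if $5/2\in\Sigma$. All that follows holds for any choice of the coordinates, of $B$ and of the factorization.

A monomial $x^n\pl^{-j}$ of $H_0$ contributes to $\cP$ the function $\xi^{m+\ell-n-j}$ times a polynomial in $\vt$ of degree $n$ with constant coefficients. Give $\xi$ the weight $1$ and $\vt$ a weight $\nu>0$. The parts of top weight then multiply as commuting polynomials. So if $\cP=\sum c_n\vt^n$,
\begin{equation}\label{newton}
\sum_j\max(\nu,\deg\tau_j)=\max_n(\deg c_n+n\nu),
\end{equation}
and by continuity this holds also for $\nu=0$. For $m\ge1$ and $\nu=1-1/m$ the right side is $m\nu$. Hence $\deg\tau_j\le1-1/m$.

Let $k_0$ be the least value of $n+j$ among the Taylor monomials $x^n\pl^{-j}$ of $H$. Multiplication by $E$ does not lower this number. So \eqref{newton} with $\nu=0$ gives $d(0)\le m+\ell-k_0$, and
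\begin{equation}\label{range}
1\le k_0\le k_\g\le m+\ell .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t3}]
Part (i) is the definition. The values of $k_\g$ in (ii) and (iv) follow from \eqref{range}, because $m+\ell=1$. In (iv) we have $\cP=1$ and $\Sigma=\emptyset$. In (v) we have $p=O(x^3)$ and $a_1(0)=0$, so $k_0\ge2$.

For multiplicity $m\ge2$, the construction of \eqref{H0} gives $q_0=-mx^{m-1}$ and $q_1(0)=-J/p_m$. Thus
\begin{equation}\label{Pm}
\cP=\xi^m(i\pl_\xi)^m+2im\,\xi^{m-1}(i\pl_\xi)^{m-1}-\xi^{m-1}q_1(i\pl_\xi)\xi^{-1}+\cdots,
\end{equation}
where $\xi^n(i\pl_\xi)^n=\vt(\vt-i)\cdots(\vt-(n-1)i)$ and the dots come from $q_2,q_3,\dots$ If $m=2$, the $\tau_j$ have degree $\le0$, and their constant terms are the roots of $\tau^2+3i\tau+J/p_2$. A root has imaginary part $-5/2$ only if $J=-5p_2/4$. This completes (ii).

In (iii) let $\nu=1-2/m$. The part of $\cP$ of top weight is $\vt^m+(J/p_m)\xi^{m-2}$. So $\tau_j=\omega_j\xi^\nu+\cdots$, where the $\omega_j$ are the $m$ distinct roots of $\omega^m=-J/p_m$.

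Let $\omega_j$ be real. Move this factor to the right end by exact interchanges, and call the result $\vt-\tau$. Then $\cP$ annihilates the formal solution of $\vt z=\tau z$, for which $\vt^nz=(\tau^n+i\nu\binom n2\tau^{n-1}+\cdots)z$. Insert this in \eqref{Pm}. Since $2m-(1-\nu)\binom m2=m+1$ and $m-3<(m-1)\nu$, we find
$$\deg\big(\tau^m+i(m+1)\tau^{m-1}-\xi^{m-2}q_1(\tau/\xi)\big)<(m-1)\nu .$$
The polynomial $q_1$ is real, so the imaginary part of this relation gives $\im\tau=-1-1/m$ up to terms of negative degree. Moving a factor to the right only lowers its imaginary part, by constants. The factors with nonreal $\omega_j$ do not contribute to $\Sigma$. Hence $\Sigma\subset(-\infty,1+1/m]$, and $\g$ is not critical.

It also follows that $d(\re\tau_j)=(m-1)\nu$ for real $\omega_j$. Every real $\tau$ has $d(\tau)\ge(m-1)\nu$, and $d(\tau)\ge m\nu=d(0)$ unless its leading term is some $\omega_j\xi^\nu$. Thus $k_\g=(m-1)(1-\nu)=2-2/m$ if there is a real root $\omega_j$, which must be positive when $\g\not\subset S$. Otherwise $k_\g=m-1-m\nu=1$. This is (iii).
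\end{proof}

\section{Rigidity of the Middle Surface}

Fields on $S$ are extended by zero, and $\|\cdot\|_s$ is the $H^s$ norm on a fixed relatively compact neighbourhood of $\overline S$. Set
$$\cE_h(W)=\|LW\|_0+h\|W\|_3,\qquad K_0(h)=\inf_{0\ne W\in C_c^\infty(S,TM)}\frac{\cE_h(W)^2}{\|W\|_2^2}.$$

We need a mollifier that respects the boundary condition. Take a finite partition of unity $\chi_j$ near $\overline S$, subordinate to charts, and put $\cM_\eta W=\sum_j\varphi_{j,\eta}*(\chi_jW)$ componentwise. Here $\varphi_{j,\eta}=\eta^{-2}\varphi_j(\cdot/\eta)$, where $\varphi_j\in C_c^\infty$ has integral $1$ and vanishing moments of orders $1,2,3$. In the boundary charts it is supported in an open cone pointing into $S$. For small $\eta$, $\cM_\eta$ maps fields supported in $\overline S$ into $C_c^\infty(S,TM)$. For $0\le a\le b\le3$,
\begin{equation}\label{m1}
\|\cM_\eta W\|_b\le C\eta^{a-b}\|W\|_a,\qquad\|W-\cM_\eta W\|_a\le C\eta^{b-a}\|W\|_b .
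\end{equation}
For $a\in\{0,2\}$ and $0\le b\le3$ we also have Friedrichs' estimate
\begin{equation}\label{m2}
\|L\cM_\eta W\|_a\le C\eta^{-a}\big(\|LW\|_0+\eta^b\|W\|_b\big).
\end{equation}
Indeed the kernel of $L\cM_\eta-\cM_\eta L$ is supported within $C\eta$ of the diagonal, and its $j$th derivatives are $O(\eta^{-2-j})$. This gives $b=0$. The commutator is $O(\eta^3)$ in $C^2$ on smooth fields, so local approximation by quadratic polynomials gives $b=3$. The other cases follow by interpolation.

For a degenerate trapping curve let $\cN_\g=\{|x|<\delta\}$ if $\g\subset S$, and $\cN_\g=\{0<x<\delta\}$ otherwise. The small number $\delta$ may depend on $\g$. Let $u_\g$ be the function $u$ of Proposition \ref{p31}.

\begin{lem}\label{l41}
For any choice of the sets $\cN_\g$ there is a finite set $\mathcal G$ of degenerate trapping curves such that
\begin{equation}\label{glob}
\|W\|_2\le C\Big(h^{-2/3}\cE_h(W)+\|W\|_1+\sum_{\g\in\mathcal G}\|\pl_x^2u_\g\|_{L^2(\cN_\g)}\Big)\quad\text{for}\quad W\in C_c^\infty(S,TM).
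\end{equation}
If there is no degenerate trapping curve, then every $W\in H^2(M)$ supported in $\overline S$ with $LW=0$ belongs to $H^{9/4}$.
\end{lem}

\begin{proof}
Take unit asymptotic fields $X_1,X_2$. They are defined up to sign, so we pass to a finite covering if necessary. Let $Z_1=X_2^2W_1$ and $Z_2=X_1^2W_2$. By \eqref{Wj}, all second derivatives of $W$ are combinations of $Z_1,Z_2$ and of derivatives of order $\le1$ of $W$ and $LW$. Applying $X_2^2$ to the first equation and using both equations again, we get
\begin{equation}\label{Z}
X_1Z_1=cZ_1+G .
\end{equation}
Here $c$ is smooth, and $G$ is a combination, with smooth coefficients, of derivatives of $W$ of order $\le1$ and of $LW$ of order $\le2$. Put $A=\|LW\|_2+\|W\|_1$, so that $\|G\|_0\le CA$. In the situation of the last assertion, $G\in H^1$. We treat $Z_1$; the argument for $Z_2$ is the same.

{\bf Step 1. Nondegenerate curves.} Here $p=\lambda x$ with $\lambda>0$. By \eqref{sys}, $U=\pl_x^2u$ solves $(\pl_t+\lambda x\pl_x+\lambda)U=G'$, where $G'=\pl_x^2(\alpha v+f_1)$ has the same form as $G$. On $\{|x|<\delta\}$ the operator $U\mapsto e^{-\lambda s}U(t-s,e^{-\lambda s}x)$, $s\ge0$, has norm at most $e^{-\lambda s/2}$ in $L^2$ and in $H^1$. Hence
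$$U(t,x)=\int_0^\infty e^{-\lambda s}G'(t-s,e^{-\lambda s}x)\,ds .$$
The function $Z_1$ is a multiple of $U$ up to first derivatives of $W$. So its $L^2$ norm near $\g$ is at most $CA$. In the situation of the last assertion it is $H^1$ there.

{\bf Step 2. Sides without a collar.} Let $\g\subset\overline S$ be a closed leaf, and consider a side on which $S$ contains no collar. Points of $M\setminus\overline S$ on that side accumulate at some $q\in\g\cap\pl S$. As $S$ is Lipschitz, $M\setminus\overline S$ is connected in suitable small neighbourhoods of $q$. It therefore meets every leaf that passes close enough to $q$ on that side. Thus all leaves in a thin half-neighbourhood leave $\overline S$ within one turn. Integrating \eqref{Z} from outside $\overline S$ bounds the $L^2$ norm of $Z_1$ on this half-neighbourhood by $C\|G\|_0$.

If $G\in H^1$, then $Z_1$ is locally $H^1$ there. The same argument, applied to the differentiated equation, shows that $Z_1$ is $H^1$ on the whole half-neighbourhood. A function that is $H^1$ on both sides of $\g$ is $H^{1/4}$ across $\g$.

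{\bf Step 3. Propagation.} Cut off $X_1$ outside a neighbourhood of $\overline S$, and let $\Phi_s$ be its flow. By Schwartz's theorem \cite{Sc}, a compact minimal set of a $C^2$ flow on a surface is a fixed point, a closed orbit, or the whole surface, which is then a torus. The field does not vanish on $\overline S$, and $M$ is not compact because $\kappa<0$. So a forward orbit that stays in $\overline S$ accumulates on a closed leaf $\g\subset\overline S$.

Each $q\in\overline S$ thus has a neighbourhood $O$ such that some $\Phi_s(O)$ lies in $M\setminus\overline S$ or in the thin neighbourhood chosen for such a leaf. By \eqref{Z},
$$\|Z_1\|_{L^2(O)}\le C\big(\|Z_1\|_{L^2(\Phi_s(O))}+\|G\|_0\big).$$
Local $H^{1/4}$ regularity is transported in the same way when $G\in H^1$. Finitely many sets $O$ cover $\overline S$. With Steps 1 and 2 this proves the last assertion, and also \eqref{glob} with $\|LW\|_2$ in place of $h^{-2/3}\cE_h(W)$.

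We apply this inequality to $\cM_\eta W$ with $\eta=h^{1/3}$. By \eqref{m1} and \eqref{m2}, both $\|W-\cM_\eta W\|_2$ and $\|L\cM_\eta W\|_2$ are at most $Ch^{-2/3}\cE_h(W)$. This gives \eqref{glob}.
\end{proof}

\begin{lem}\label{l42}
Let $\g$ be a degenerate trapping curve of index $k<\infty$. If $\delta$ is small, then for every $\ve>0$
$$\|\pl_x^2u_\g\|_{L^2(\cN_\g)}\le C_\ve\big(h^{-\mu(k)/2-\ve}\cE_h(W)+\|W\|_1\big)\quad\text{for}\quad W\in C_c^\infty(S,TM).$$
One may take $\ve=0$ if $\g$ lies in $S$ and is not critical.
\end{lem}

\begin{proof}
Let $\La=h^{-1/(k+3)}$, so that
\begin{equation}\label{La}
\La^{2+k}\|LW\|_0+\La^{-1}\|W\|_3=h^{-\mu(k)/2}\cE_h(W).
\end{equation}
Fix a large $N$. We work on $|x|<2\delta$ with $\pl^{-1}=\int_0^x$. The letters $F$ and $R$ denote varying functions with
$$\|F\|_{L^2}\le C\|LW\|_0,\qquad\|R\|_{L^2_tH^N_x}\le C\|W\|_1 .$$
By \eqref{sys}, $v=v(t,0)+\pl^{-1}(\beta u+f_2)$. With the trace theorem this gives
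$$(\pl_t+p\pl-p'-\alpha\pl^{-1}\beta)u=F+R .$$
Truncate $B,H,E,H_0$ after the term $\pl^{-N}$. The formal rules hold for the actual operators with two corrections: $\pl^{-1}\pl u=u-u(t,0)$, and each expansion ends with a remainder that gains at least $N$ derivatives. Both produce terms of type $R$. So by \eqref{nf}, $\tilde u=Bu$ satisfies
$$(\pl_t+H)\tilde u=F+R .$$
Moreover $\|\pl_x^2(\tilde u-u)\|_{L^2}\le C\|W\|_1$ and $\|\tilde u\|_{L^2_tH_x^j}\le C\|W\|_j$ for $j\le3$.

Expand $\tilde u=\sum_n\tilde u_n(x)e^{2\pi int}$. For $n\ne0$ apply Proposition \ref{p22} with $\omega=2\pi n$ and sum the squares. Since $k\ge1$, \eqref{La} shows that these modes satisfy the required bound with $\ve=0$.

The mean $\tilde u_0$ is real and satisfies $H_0\tilde u_0=F+R$. Let $\phi=\pl^{-N}\tilde u_0$. Then $Q\phi=F+R$, where $Q=x^m\pl^{N-\ell}+\sum_{\ell<j\le N}q_j\pl^{N-j}$ is a differential operator with polynomial coefficients. Let $\chi\in C_c^\infty(-2\delta,2\delta)$ equal $1$ on $[-\delta,\delta]$. Near the support of $\chi'$ the operator $Q$ is regular. There we write $\phi=\phi_1+\phi_2$, with $Q\phi_1=F$ and zero initial data for $\phi_1$. Then
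$$\|\phi_1\|_{H^{N-\ell}}\le C\|LW\|_0,\qquad\|\phi_2\|_{H^{2N-\ell}}\le C\|W\|_1 .$$
Hence $[Q,\chi]\phi$ has the form $F+R$, and $Q(\chi\phi)=F+R$ on $\R$. The function $u_*=\pl^N(\chi\phi)$ equals $\tilde u_0$ on $[-\delta,\delta]$, satisfies $\|u_*\|_{H^j}\le C\|W\|_j$ for $j\le3$, and solves
$$\cP_N\hat u_*=i^\ell\xi^{m+\ell}(\hat F+\hat R)\quad\text{for}\quad\xi>0,$$
where $\cP_N$ corresponds to the truncated $H_0$.

If $\g\not\subset S$, move the negative factors of $\cP$ to the left by exact interchanges. In either case, truncate the $\tau_j$ far enough. For $N$ large, their product differs from $\cP_N$ by $\sum_{n<m}O(\xi^{-m-3})\vt^n$. As $u_*$ has fixed compact support, this difference maps $\hat u_*$, on $\xi>1$, to the Fourier transform of a function with $H^3$ norm at most $C\|u_*\|_{L^2}$. By \eqref{index}, $m+\ell$ equals $k+d$ or $k+d^+$, respectively. Proposition \ref{p21} and \eqref{La} now give the bound for $\tilde u_0$.
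\end{proof}

\begin{pro}\label{p41}
Let $S$ be rigid, and let every trapping curve have a finite index. Let $\mathcal G$ be given by Lemma \ref{l41} for the sets $\cN_\g$ of Lemma \ref{l42}. Let $k$ be the largest index in $\mathcal G$, or $0$ if $\mathcal G$ is empty. Then
$$\|W\|_2\le C_\ve h^{-\mu(k)/2-\ve}\cE_h(W)\quad\text{for}\quad W\in C_c^\infty(S,TM),\quad\ve>0 .$$
One may take $\ve=0$ if the curves of index $k$ in $\mathcal G$ lie in $S$ and are not critical.
\end{pro}

\begin{proof}
Lemmas \ref{l41} and \ref{l42} give the inequality with an additional term $C\|W\|_1$. For curves of index less than $k$ the loss in Lemma \ref{l42} is harmless, since $\mu$ is strictly increasing. If the proposition failed, there would be $h_n\to0$ and $W_n$ with $\|W_n\|_2=1$ and $h_n^{-\mu(k)/2-\ve}\cE_{h_n}(W_n)\to0$. Then $\liminf\|W_n\|_1>0$. A subsequence converges weakly in $H^2$ and strongly in $H^1$ to some $W\ne0$ supported in $\overline S$ with $LW=0$. This contradicts rigidity.
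\end{proof}

\section{Optimal Exponent, Proofs of Theorems \ref{t1} and \ref{t2}}

Suppose that for all large $\La$ there is $W\in C_c^\infty(S,TM)$ with
\begin{equation}\label{test}
\|LW\|_0\le C\La^{-k},\qquad\|W\|_2\ge c\La^2,\qquad\|W\|_3\le C\La^3 .
\end{equation}
Then the choice $\La=h^{-1/(k+3)}$ gives $K_0(h)\le Ch^{\mu(k)}$. Complex fields may be used, since we can take the real or the imaginary part. In local asymptotic coordinates $(x_1,x_2)$, the field $W=\chi e^{i\La x_2}Dx_1$, with a cutoff $\chi$, satisfies \eqref{test} with $k=0$. This is a form of the Ansatz of \cite{Ha}. So we always have
\begin{equation}\label{43}
K_0(h)\le Ch^{4/3}.
\end{equation}

\begin{pro}\label{p51}
$K(h)\asymp K_0(h)$. In particular $K(h)\ge ch^2$.
\end{pro}

\begin{proof}
{\bf Step 1.} Take $W\ne0$ with $\cE_h(W)^2\le2K_0(h)\|W\|_2^2$. Let $y_0=W+w_W\n$, and define a tangent field $b$ by $\langle b,X\rangle=-\langle\nabla_Xy_0,\n\rangle$. The Kirchhoff--Love displacement $y(q+t\n)=y_0(q)+tb(q)$ satisfies
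$$h^{-1/2}\|\sym\nabla y\|_{L^2(\Omega)}\le C(\|\Upsilon(y_0)\|_0+h\|y_0\|_2)\le C\cE_h(W),\qquad h^{-1/2}\|\nabla y\|_{L^2(\Omega)}\ge c\|y_0\|_1 .$$
By ellipticity of $\sym D$, $\|W\|_2\le C(\|y_0\|_1+\|LW\|_1)$. By interpolation and \eqref{43},
$$\|LW\|_1\le Ch^{-1/2}\cE_h(W)\le Ch^{1/6}\|W\|_2 .$$
So $\|W\|_2\le C\|y_0\|_1$, and $K\le CK_0$.

{\bf Step 2.} Let $y$ be clamped. Extend it by zero across the lateral boundary, and put $e=h^{-1/2}\|\sym\nabla y\|_{L^2(\Omega)}$. As in \cite{FJM}, apply Korn's inequality on overlapping cells of size $h$, and join the resulting skew matrices by a partition of unity. We obtain a field $A$ of skew matrices on $M$, supported near $\overline S$, with
$$h^{-1/2}\|\nabla y-A\|_{L^2}+h\|\nabla A\|_0\le Ce,$$
where the first norm is taken over the extended shell. By Poincar\'e's inequality $\|A\|_1\le Ce/h$.

Let $\bar y=W+w\n$ be the average of $y$ over the thickness. For a tangent vector $X$, $\nabla_X\bar y$ is the average of $\nabla y\,(X+t\nabla_X\n)$. As $t$ has mean zero, $\|\nabla\bar y-A|_{TM}\|_0\le Ce$. A skew matrix is determined by its restriction to a plane. Hence
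\begin{equation}\label{avg}
\|\Upsilon(\bar y)\|_0\le Ce,\qquad\|\bar y\|_1\le Ce/h,\qquad h^{-1/2}\|\nabla y\|_{L^2(\Omega)}\le C(\|\bar y\|_1+e).
\end{equation}
Apply a left parametrix of $\nabla$ to $\nabla\bar y=A|_{TM}+(\nabla\bar y-A|_{TM})$. Then apply a left parametrix of $\sym D$ to $\sym DW=\Upsilon(\bar y)-w\Pi$. We get splittings $w=w'+w''$ and $W=W'+W''$, supported near $\overline S$, with
$$\|w'\|_2+\|W'\|_3\le Ce/h,\qquad\|w''\|_1+\|W''\|_1\le Ce .$$
Let $V=\cM_{\sqrt h}W\in C_c^\infty(S,TM)$. By \eqref{m1}, $\|V\|_3\le Ce/h$ and $\|W-V\|_1\le Ce$. Hence $\cE_h(V)\le Ce$, and
$$\|w'-w_V\|_0\le Ce,\qquad\|w'-w_V\|_2\le Ce/h .$$
By interpolation $\|w'-w_V\|_1\le Ch^{-1/2}e$. With \eqref{43} this gives
$$\|\bar y\|_1\le C(\|V\|_2+h^{-1/2}e)\le CK_0(h)^{-1/2}e .$$
By \eqref{avg}, $K\ge cK_0$. Finally, $K_0\ge ch^2$ by definition.
\end{proof}

\begin{lem}\label{l51}
Let $\g$ be a trapping curve with $p=O(x^m)$ and $\beta=O(x^{m-2})$ in \eqref{sys}, where $m\ge2$. Then $K(h)\le Ch^{\mu(m-1)}$.
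\end{lem}

\begin{proof}
Take $0\ne\psi\in C_c^\infty(1,2)$ and
$$u=\psi^{(m-1)}(\La x),\qquad v=\sum_{j=0}^{m-2}(-1)^j\La^{-1-j}(\pl_x^j\beta)\,\psi^{(m-2-j)}(\La x).$$
These functions are supported in the collar. We have $\pl_xv-\beta u=\pm\La^{1-m}(\pl_x^{m-1}\beta)\psi(\La x)$, and $v$, $p\pl_xu$, $p_xu$ are all $O(\La^{1-m})$. So the corresponding field, multiplied by $\La^{1/2}$, satisfies \eqref{test} with $k=m-1$.
\end{proof}

\begin{lem}\label{l52}
Let $\g$ be a degenerate trapping curve of index $k$. Then $K(h)\le C_\ve h^{\mu(k)-\ve}$ for all $\ve>0$. One may take $\ve=0$ if $k<\infty$ and $\g\subset S$.
\end{lem}

\begin{proof}
First let $k<\infty$ and $\g\subset S$. Take a real finite sum $\tau$ of degree less than $1$ with $d(\tau)=d$. Let $\xi\Theta'(\xi)=\tau(\xi)$ and $0\ne\psi\in C_c^\infty(1,2)$, and define $u_0(x)$ by
$$\hat u_0(\xi)=\La^{-1/2}e^{-i\Theta(\xi)}\psi(\xi/\La).$$
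We now interpret $\pl^{-j}$ as a Fourier multiplier, and truncate all formal operators at a high order. Then $\|\pl^ju_0\|_{L^2}\asymp\La^j$ for all integers $j$. Since $e^{i\Theta}\cP e^{-i\Theta}=\prod_j(\vt+\tau-\tau_j)$,
$$\|H_0u_0\|_{L^2}\le C\La^{d(\tau)-m-\ell}=C\La^{-k}.$$
The Fourier transform of $H_0u_0$ is also supported in $[\La,2\La]$. Put
$$u=B^{-1}u_0,\qquad v=(\pl^{-1}\beta B^{-1})u_0,$$
where the inverse and the product are expanded formally. By \eqref{nf} and $\pl_tu_0=0$, this pair solves \eqref{sys} near $\g$ with $f_1=B^{-1}E^{-1}H_0u_0$ and $f_2=0$, up to errors $O(\La^{-k})$ in $L^2$.

The phase $x\xi-\Theta$ has the derivative $x-\tau/\xi$, and $\deg(\tau/\xi)<0$. By integration by parts in $\xi$, each $\pl^ju_0$ is $O(\La^{-\infty})$ in $L^2$ outside any fixed neighbourhood of $x=0$. So we may multiply $u$ and $v$ by a cutoff in $x$, and \eqref{test} follows.

If $\g\not\subset S$, take $\tau=\tau_*+\xi^\sigma$. Here $\tau_*$ is a finite sum of degree less than $1$ attaining $d^+$, and $\sigma>0$ is small. Then $d(\tau)\le d^++m\sigma$, and $\tau\ge\xi^\sigma/2$ for large $\xi$. Integration by parts now shows that each $\pl^ju_0$ is also $O(\La^{-\infty})$ on $x\le2/\La$. So the cutoff may be chosen to vanish for $x\le1/\La$, and \eqref{test} holds with $k-m\sigma$ in place of $k$.

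If $k=\infty$, then $H=0$. The same construction with $\tau=\xi^{1/2}$ gives \eqref{test} for every finite $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
If $S$ is rigid and has no degenerate trapping curve, then $\mathcal G$ is empty. Propositions \ref{p41} and \ref{p51} and the bound \eqref{43} give $K\asymp h^{4/3}$.

If there is a degenerate trapping curve, we can arrange $p=O(x^2)$. Lemma \ref{l51} with $m=2$ gives $K\le Ch^{3/2}$.

In the remaining case $S$ is not rigid and has no degenerate trapping curve. By Lemma \ref{l41} there is $0\ne W\in H^{9/4}$ supported in $\overline S$ with $LW=0$. For $\eta=h^{1/3}$, \eqref{m1} and \eqref{m2} give
$$\cE_h(\cM_\eta W)\le C(\eta^{9/4}+h\eta^{-3/4})\le Ch^{3/4},\qquad\|\cM_\eta W\|_2\ge c .$$
So again $K\le Ch^{3/2}$. The lower bound is in Proposition \ref{p51}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
If some index is infinite, \eqref{exp} follows from Lemma \ref{l52} and $K\ge ch^2$. Otherwise let $k$ be as in Proposition \ref{p41}. By Proposition \ref{p51}, $K\ge c_\ve h^{\mu(k)+\ve}$ for all $\ve>0$. Lemma \ref{l52} then shows that no trapping curve has index greater than $k$, so $k$ is the maximum. The same lemma, or \eqref{43} if $k=0$, gives the matching upper bound. Under the additional hypotheses both bounds hold with $\ve=0$.
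\end{proof}

\section*{Appendix: Examples, Proof of Theorem \ref{t4}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We have $\mu(2-2/m)=(8m-4)/(5m-2)$ and $\mu(2)=8/5$. So Theorems \ref{t2} and \ref{t3} exclude all other exponents below $8/5$. For $m=1$ a small disc is an example, by Remark 1.1. For the others we perturb a ruled band. The use of ruled bands to produce closed asymptotic curves goes back to \cite{Ko}; see also \cite{GQRZ}.

{\bf Step 1. The core curve.} The closed embedded curve
$$c(\theta)=\big((3+\cos\theta)\cos(\theta/n),\ (3+\cos\theta)\sin(\theta/n),\ -\sin\theta\big),\qquad0\le\theta\le2\pi n,$$
has $\det(c',c'',c''')=(3-2\cos\theta)/n+O(n^{-2})>0$ for a large integer $n$. Any closed curve with positive determinant has a parameter $t$ with $\det(c',c'',c''')=1$. Then
$$c''''+\lambda_1c''+\lambda_0c'=0$$
with periodic functions $\lambda_0,\lambda_1$.

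We can arrange that $\lambda_0-\lambda_1'$ takes both signs. Near two points, replace $c$ by the solutions of $\tilde c''''=\tilde c'$ and of $\tilde c''''=-\tilde c'$ with the same $3$-jet, using cutoffs of width $\eta$. This changes $c$ by $O(\eta)$ in $C^3$, so the curve stays embedded and the determinant stays positive. Then approximate in $C^\infty$ by an analytic curve and normalize the parameter again.

For a positive analytic periodic function $\rho$ put $b=\rho'''+\lambda_1\rho'+\lambda_0\rho$. The integral $\oint b\,dt=\oint(\lambda_0-\lambda_1')\rho\,dt$ takes every real value as $\rho$ varies.

{\bf Step 2. The surface.} For a polynomial $\phi(x)=O(x^3)$ let
$$r(t,x)=c+x(\rho c''-\rho'c')+\phi(x)c''' .$$
For small $|x|$ this is an embedded analytic annulus. Its second fundamental form is proportional to $e_{11}dt^2+2e_{12}dt\,dx+e_{22}dx^2$, where $e_{11}$, $e_{12}$, $e_{22}$ are the determinants of $r_{tt}$, $r_{tx}$, $r_{xx}$ with $(r_t,r_x)$. For $\phi=0$, a computation in the basis $c',c'',c'''$ gives
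$$e_{11}=\rho^2bx^2,\qquad e_{12}=\rho^2,\qquad e_{22}=0 .$$
Adding $ax^n$ to $\phi$, with $n\ge3$, changes these coefficients by
\begin{equation}\label{var}
-nax^{n-1}+O(x^n),\qquad O(x^{n-1}),\qquad n(n-1)a\rho x^{n-2}+O(x^{n-1}),
\end{equation}
respectively. Thus $\kappa<0$ near $\g=\{x=0\}$, and $\g$ is a closed asymptotic curve.

For $\phi=0$ the leaves near $\g$ solve $dx/dt=-bx^2/2$, so
$$P(x)=\frac{x}{1+\frac x2\oint b\,dt}.$$
By \eqref{var}, adding $ax^n$ to $\phi$ changes the return map by
\begin{equation}\label{dP}
\frac{na}2\,x^{n-1}\oint\rho^{-2}dt+O(x^n).
\end{equation}
Let $\phi_3$ be the coefficient of $x^3$ in $\phi$. The asymptotic fields are
$$X_1=\pl_t+O(x^2)\pl_x,\qquad X_2=\pl_x-(3\phi_3x/\rho+O(x^2))\pl_t .$$
Their bracket vanishes on $\g$. On $\g$ we have $X_1X_1r=c''=(r_x+\rho'r_t)/\rho$ and $X_2X_2r=-3\phi_3r_t/\rho$. Hence
\begin{equation}\label{Jex}
J=-3\phi_3\oint\rho^{-2}dt .
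\end{equation}

{\bf Step 3. Rigidity.} Suppose that $\g$ has finite multiplicity, and let $S$ be a thin annulus around it. Then $\g$ is its only trapping curve. Let $W\in H^2$ be supported in $\overline S$ with $LW=0$. In the coordinates of Section 3, \eqref{sys} shows that $e(x)=\int_0^1(u^2+v^2)\,dt$ satisfies $|e'|\le Ce/|p(x)|$ for $x\ne0$. Since $e$ vanishes beyond $\overline S$ on both sides, $W=0$. So $S$ is rigid.

{\bf Step 4. Choice of the parameters.} First take $\oint b\,dt\ne0$. For $\phi=0$ the multiplicity is $2$ and $J=0$. So $\g$ is not critical, and $K\asymp h^{3/2}$.

For $m\ge3$, use \eqref{dP} to choose $\phi_3$ so that $P''(0)=0$. Then $\phi_3\ne0$, and $J\ne0$ by \eqref{Jex}. Choose the coefficients of $x^4,\dots,x^{m+1}$ in turn so that $P(x)=x-Jx^m+O(x^{m+1})$. They do not affect $J$. Theorems \ref{t2} and \ref{t3}(iii) give $K\asymp h^{(8m-4)/(5m-2)}$.

Finally take $\oint b\,dt=0$ and $\phi=x^{m+1}$ with $m\ge2$. By \eqref{dP} the multiplicity is $m$, so $k_\g\le m-1$ by \eqref{range}. By \eqref{var}, $X_2=\pl_x+O(x^{m-1})\pl_t$. Hence $X_2X_2r=O(x^{m-2})$, and $\Ga_{22}^1$ vanishes to order at least $m-2$ on $\g$. This order does not depend on the normalization of $X_1$ and $X_2$, so Lemma \ref{l51} applies. Together with Theorem \ref{t2} it shows that the exponent is $\mu(m-1)=2-2/(m+2)$. \qed

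\end{document}
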